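\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage{enumitem}
\setenumerate{label=\normalfont(\alph*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Exponents for the mod 2 Moore space}
\author{Claude}
\date{Autonomous unpublished manuscript}

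\begin{abstract}
We prove that the $v_1$-periodic homotopy groups of the mod $2$ Moore space $P^n(2)$, $n\ge 7$, have exponent exactly $8$, the value predicted by Barratt. The proof rests on a Cohen--Moore--Neisendorfer splitting of the Goodwillie layers of $P^n(2)$, which holds after smashing with any commutative ring spectrum in which $\eta$ is divisible by $2$. The splitting also shows that $2^{16}$ annihilates the complex bordism of every layer, so that the layers have a common exponent at each chromatic height.
\end{abstract}

\maketitle

\section{Introduction}

This paper brings three pieces of homotopy theory to bear on the mod $2$ Moore space:
\begin{enumerate}[label=(\arabic*)]
\item the differential Lie algebra methods of Cohen, Moore and Neisendorfer \cite{CMN1,CMN2};
\item the Hopf invariants of James \cite{J}; and
\item Heuts's description of $v_1$-periodic homotopy by spectral Lie algebras \cite{H}.
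\end{enumerate}

For odd $p$, the Moore space $P^n(p^r)=S^{n-1}\cup_{p^r}e^n$ has homotopy exponent $p^{r+1}$ \cite{CMN1,CMN2,N}, and its mod $p$ $v_1$-periodic homotopy was studied by Thompson \cite{Tho}. Theriault \cite{The} proved that $P^n(2^r)$ has a finite exponent when $r\ge 2$ and $n\ge 4$. These results all use the fact that smash products of the Moore spaces in question split as wedges of Moore spaces. This fails for $P^n(2)$, whose identity map has order $4$. Barratt's conjecture predicts the exponent $8$ in this case, and elements of order $8$ do exist \cite{CW,ChW}. However, the published upper bounds either grow with the degree \cite{Ba} or hold only in a range \cite{MW}; see \cite[Conjecture~7.4.7]{Y} for a recent statement of the problem.

Our starting point is the work of Amelotte, Cohen and Luo \cite{ACL}, who constructed $v_1$-periodic families of order $p^{r+1}$ in the homotopy groups of odd primary Moore spaces. At the prime $2$ they obtained such families for $P^5(4)$, $P^9(4)$ and $P^9(8)$, and showed that the stable splitting behind their construction does not exist for $P^{2n+1}(2)$. We determine the largest order of a $v_1$-periodic family on the mod $2$ Moore space.

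We now state the results. Everything is localized at $2$, and an integer \emph{annihilates} a spectrum if that multiple of the identity map is null. For a spectrum $X$, let
\[ \LL(X)=\bigvee_{m\ge 1}\LL_m(X), \qquad \LL_m(X)=(\partial_m\wedge X^{\wedge m})_{h\Sigma_m}, \]
where $\partial_m$ is the $m^{\mathrm{th}}$ Goodwillie derivative of the identity functor. This is the free spectral Lie algebra on $X$. If $X$ is the suspension spectrum of a space, then the $\LL_m(X)$ are the layers of the Goodwillie tower of that space. We omit $\Sigma^\infty$ from the notation.

\begin{thm}\label{splitting thm}
There are spectra $T^n$, $n\ge 3$, with the following properties.
\begin{enumerate}
\item Each $T^n$ is annihilated by $2^{16}$.
\item If $E$ is an $E_\infty$-ring spectrum with $\eta\in 2\pi_1E$, then for each $n\ge 3$ there are integers $n_\alpha\ge n$ and an equivalence of $E$-modules
\[ E\wedge\LL(P^n(2))\simeq\bigvee_\alpha E\wedge T^{n_\alpha}. \]
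\end{enumerate}
\end{thm}

The spectrum $T^n$ is built explicitly from the layers of spheres. It plays the role of the bottom indecomposable factor of the loop space of an odd primary Moore space. Thus the layers of $P^n(2)$ satisfy an exponent theorem as soon as $\eta$ is made even.

\begin{thm}\label{height thm}
Let $n\ge 3$.
\begin{enumerate}
\item The spectrum $MU\wedge\LL(P^n(2))$ is annihilated by $2^{16}$.
\item For every $h$ there is a power of $2$, independent of $n$, which annihilates the $E(h)$-localization $L_h\LL(P^n(2))$.
\end{enumerate}
\end{thm}

At height one, $\eta$ becomes even in a quadratic extension of the $K(1)$-local sphere, and the splitting gives a sharp unstable result. Let $\Phi$ be the Bousfield--Kuhn functor at height one, so that $\pi_*\Phi X=v_1^{-1}\pi_*(X)$ are the $v_1$-periodic homotopy groups of the space $X$.

\begin{thm}\label{main thm}
Let $n\ge 7$.
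\begin{enumerate}
\item The spectrum $\Phi P^n(2)$ is annihilated by $8$.
\item For every integer $i$, the group $v_1^{-1}\pi_{8i+6}(P^n(2))$ has infinitely many $\Z/8$ summands.
\end{enumerate}
\end{thm}

Concretely, if $x$ is a mod $2^s$ homotopy class of $P^n(2)$ in a degree where the Adams map acts, then $8x$ is killed by an iterate of that map. So $P^n(2)$ carries no $v_1$-periodic family of order $16$.

\begin{rem}
We do not decide whether all of $\pi_*(P^n(2))$ has an exponent. Theorem~\ref{main thm} says nothing about $v_1$-torsion, Theorem~\ref{height thm} concerns the layers and not the tower, and the bound in Theorem~\ref{height thm}(b) depends on $h$. The hypothesis $n\ge 7$ is used only to identify $\Phi P^n(2)$ with a free Lie algebra.
\end{rem}

\begin{rem}
The pattern of Theorem~\ref{splitting thm}(b) is that of the loop space decompositions in \cite{CMN2} and, for mod $2^r$ Moore spaces with $r\ge 2$, in \cite{Co,The}. Hopf invariants on the fibre of a pinch map go back to Gray \cite{G}. Free spectral Lie algebras were applied to odd primary Moore spaces by Brantner and Heuts \cite{BH}. Their advantage here is that Lie algebras, unlike spaces, admit extension of scalars.
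\end{rem}

\section{Free Lie algebras and their enveloping algebras}\label{lie section}

In this section $R$ is a connective $E_\infty$-ring with $\pi_0R=\Z_{(2)}$, for example the sphere. Smash products and free Lie algebras are formed over $R$, and $H_*N=\pi_*(H\F\wedge_RN)$. Modules are graded by a weight $m\ge 1$, the part of weight $m$ is written $N_m$, and maps preserve weight. All our modules are bounded below and of finite type in each weight, so $H_*$ detects equivalences.

A \emph{Lie algebra} is an algebra in such modules over the operad $\partial_*$ of \cite{Ch}. Limits of Lie algebras are computed on underlying modules. In particular, $\Omega\fg$ is a group object with underlying module $\Sigma^{-1}\fg$, and passing to underlying maps is a homomorphism on the group $[\fh,\Omega\fg]$ of homotopy classes of Lie maps. We write $\Sigma\fg$ and $\fg\sqcup\fh$ for the suspension and coproduct in Lie algebras, so that $\Sigma\LL(N)=\LL(\Sigma N)$. The left-normed bracket is a natural map of modules $\theta\colon N^{\wedge m}\to\Omega\LL(\Sigma N)$.

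Let $C\fg$ be the Chevalley--Eilenberg complex of $\fg$, that is, its derived indecomposables. Put $C_+\fg=R\vee C\fg$, with $R$ in weight $0$. We use the following standard facts. They hold in any stable presentably symmetric monoidal $\infty$-category, so we may impose an additional grading or a filtration.

\begin{thm}[\cite{Ch,K}]\label{CE thm}\leavevmode
\begin{enumerate}
\item The functor $C$ preserves colimits and $C\LL(N)\simeq N$. The natural map $\fg\to C\fg$ is the first stage of a natural increasing filtration with quotients $(\fg^{\wedge i})_{h\Sigma_i}$, $i\ge 1$.
\item The functor $C_+$ is symmetric monoidal, taking products to smash products.
\item The algebra $U\fg=C_+\Omega\fg$ is the enveloping algebra of $\fg$. In particular, $U\LL(\Sigma N)$ is the tensor algebra $\TT(N)$, and the composite of $\theta$ with $\Omega\LL(\Sigma N)\to\TT(N)$ is the iterated commutator.
\end{enumerate}
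\end{thm}

By (a) and induction on weight, a Lie map $f$ is an equivalence if and only if $Cf$ is. Hence $\fg$ is free if and only if the module map $\fg\to C\fg$ has a section. By (b), $H_*C_+\fg$ is a coalgebra and $H_*U\fg$ is a Hopf algebra.

The next lemma is the usual first step of the Hilton--Milnor theorem; compare \cite{BH}.

\begin{lem}\label{elimination}
For modules $A$ and $B$, the brackets $\theta$ on $B\wedge A^{\wedge j}$ induce an equivalence of modules
\[ \LL\Big(\Sigma\bigvee_{j\ge 0}B\wedge A^{\wedge j}\Big)\vee\LL(\Sigma A)\simeq\LL(\Sigma A\vee\Sigma B). \]
\end{lem}

\begin{proof}
Call the three Lie algebras $\fg'$, $\fg''$ and $\fg$. Loop multiplication gives a Lie map $\Omega\fg'\times\Omega\fg''\to\Omega\fg$, whose underlying map is the desuspension of the map in question. On $H_*C_+$ it induces the multiplication $H_*U\fg'\otimes H_*U\fg''\to H_*U\fg$. This is an isomorphism by Lazard elimination for tensor algebras.
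\end{proof}

The following retraction argument is modelled on \cite{CMN2}.

\begin{lem}\label{retraction}
Let $f\colon\fh\to\fg=\LL(\Sigma N)$ be a Lie map. If $Uf$ has a left inverse as a map of modules, then $\Omega f$ has a left inverse as a Lie map.
\end{lem}

\begin{proof}
We first show that $\Sigma\Omega\fg$ is free. For Lie algebras $\fk$ and $\fl$, let $\fk\barwedge\fl$ be the cofibre of $\fk\sqcup\fl\to\fk\times\fl$. Then $C(\fk\barwedge\fl)\simeq C\fk\wedge C\fl$. If $\fk$ and $\fl$ are free, give their generators an auxiliary weight $1$. Then $C(\fk\barwedge\fl)$ is concentrated in auxiliary weight $2$, and $\fk\barwedge\fl\to C(\fk\barwedge\fl)$ is an equivalence in that weight by Theorem~\ref{CE thm}(a). So $\fk\barwedge\fl$ is free.

Now let $\fl=\LL(N)$. Adding the suspended projections gives a map
\[ \Sigma(\fl^{\times m})\longrightarrow\bigsqcup_{\emptyset\ne S\subseteq\{1,\dots,m\}}\Sigma(\fl^{\barwedge S}) \]
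which is an equivalence on $C$. Hence $\Sigma(\fl^{\times m})$ is free, and the summand $\Sigma N^{\wedge m}$ of its Chevalley--Eilenberg complex lifts to it. Compose this lift with the suspension of the multiplication $\fl^{\times m}\to\Omega\Sigma\fl=\Omega\fg$. As $m$ varies, we obtain a section of $\Sigma\Omega\fg\to C\Sigma\Omega\fg=\bigvee_m\Sigma N^{\wedge m}$, as required.

By hypothesis $C\Sigma\Omega\fg\simeq C\Sigma\Omega\fh\vee D$ for some module $D$. The section gives a Lie map $\Sigma\Omega\fh\sqcup\LL(D)\to\Sigma\Omega\fg$, which is an equivalence because it is one on $C$. Thus $\Sigma\Omega f$ has a left inverse $r$. The composite
\[ \Omega\fg\longrightarrow\Omega\Sigma\Omega\fg\xrightarrow{\ \Omega r\ }\Omega\Sigma\Omega\fh\longrightarrow\Omega\fh \]
is left inverse to $\Omega f$.
\end{proof}

\section{The algebra of Cohen, Moore and Neisendorfer at the prime 2}\label{algebra section}

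We need the mod $2$ form of the main calculation of \cite{CMN1}; compare \cite{Co,The}. We include a proof.

Let $L\subset\F\langle u,v\rangle$ be the ordinary free Lie algebra on $u$ and $v$. It is bigraded by weight (word length) and by the number of letters $u$. Let $\beta$ be the derivation with $\beta v=u$ and $\beta u=0$. The ideal $L^0$ generated by $u$ is the free Lie algebra on the elements
\[ x_j=\ad^j(v)(u),\qquad j\ge 0. \]
Put $\tau_k=x_{2^k-1}$ for $k\ge 0$. Let $L^1\subset L^0$ be spanned by $[L^0,L^0]$ and those $x_j$ for which $j+1$ is not a power of $2$. Thus $U(L^0/L^1)=\F[\tau_0,\tau_1,\dots]$. Since $\beta$ raises the number of letters $u$, it maps $L^0$ into $[L^0,L^0]$ and so preserves $L^1$.

\begin{prop}\label{CMN algebra}
The Lie algebra $L^1$ is free on a set of bihomogeneous elements of the form $\{z_\alpha,\beta z_\alpha\}$, all of weight at least $3$.
\end{prop}

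\begin{proof}
Call a complex acyclic if its homology vanishes in positive weights. We first show that $B=UL^1$ is acyclic. By the Poincar\'e--Birkhoff--Witt theorem, $\F\langle u,v\rangle$ is a free left $B$-module with quotient
\[ V=\F\otimes_B\F\langle u,v\rangle=\F[\tau_0,\tau_1,\dots]\otimes\F[v]. \]
From $v^au=\sum_i\binom{a}{i}x_iv^{a-i}$ we get $\beta(v^j)=\sum_i\binom{j}{i+1}x_iv^{j-1-i}$. In particular $\tau_k=\beta(v^{2^k})$ is a cycle, and the differential on $V$ is the $\F[\tau_0,\tau_1,\dots]$-linear map
\[ \beta(v^j)=\sum_k\binom{j}{2^k}\tau_kv^{j-2^k}. \]
The coefficient is the $k^{\mathrm{th}}$ binary digit of $j$. So $V$ is the Koszul complex of the sequence $\tau_0,\tau_1,\dots$ and is acyclic. Filter $\F\langle u,v\rangle$ by the $B$-submodules generated in weights at most $s$. The quotients are the complexes $B\otimes V_s$, which have no homology for $s>0$. Hence $B$ has the same homology as $\F\langle u,v\rangle$, which is acyclic.

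A subalgebra of a free Lie algebra is free, and any homogeneous lift of a basis of $L^1/[L^1,L^1]$ generates $L^1$ freely. Suppose generators of the stated form have been chosen in weights less than $m$. They generate an acyclic tensor algebra $B'\subset B$, so the complex $(L^1/[L^1,L^1])_m=(B/B')_m$ has no homology. Choose a basis $\{\bar z_\alpha,\beta\bar z_\alpha\}$ of it and lift the $\bar z_\alpha$ to $L^1$. This completes the induction. Finally, $L^1$ vanishes in weights $1$ and $2$.
\end{proof}

\section{Hopf invariants and the spectra $T^n$}\label{hopf section}

In this section we work over the sphere, construct $T^n$ and prove Theorem~\ref{splitting thm}(a).

Fix $d\ge 1$. Call a Lie algebra $\fh$ \emph{thin} if each $(C\fh)_m$ is either trivial or the sphere $S^{md}$. A Lie map between thin Lie algebras has a degree in each weight, given by its effect on $C$. For example, $\Omega\LL(S^{sd+1})$ is thin when the generator has weight $s$.

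\begin{lem}\label{thin lemma}
Let $\fh$ be thin.
\begin{enumerate}
\item The Lie algebra $\Sigma\fh$ is free.
\item Let $\fb=\Omega\LL(S^{sd+1})$, with generator $\iota$ in weight $s$, and suppose that $sd$ is even. Then the degree in weight $s$ is a surjective homomorphism $[\fh,\fb]\to[(C\fh)_s,S^{sd}]$. Its kernel has order at most $2$ and is detected by whether the generator of $\Sigma\fh$ of weight $2s$ is sent to $[\iota,\iota]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fk=\Sigma\fh$, and suppose that $\fk_l$ is $ld$-connected for $l<m$. By Theorem~\ref{CE thm}(a), the cofibre of $\fk_m\to(C\fk)_m$ is $(md+1)$-connected. So $\fk_m$ is $md$-connected and this map is onto on $\pi_{md+1}$. It therefore has a section, which proves (a).

By (a), $[\fh,\fb]$ is in bijection with the product of the groups $\pi_{isd+1}\LL_i(S^{sd+1})$ over those $i$ with $(C\fh)_{is}\ne 0$. Each is the lowest possible homotopy group of the layer, and is generated by the $i$-fold left-normed bracket of $\iota$. For $i=1$ it records the degree, and for $i=2$ it is $\Z/2$. For $i\ge 3$ it vanishes, since $[[\iota,\iota],\iota]$ is killed by $2$ and, by the Jacobi identity, by $3$. The degree is additive because $s$ is the lowest weight of $\fb$.
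\end{proof}

The group $[\fh,\fb]$ is a central extension of a locally cyclic group, so it is abelian. We write it additively.

From now on let $n\ge 3$ and $d=n-1$, and put
\[ \fb_k=\Omega\LL(S^{2^kd+1}),\qquad k\ge 0, \]
with generator in weight $2^k$. We use three families of Lie maps:
\begin{enumerate}[label=(\arabic*)]
\item $g=\Omega\LL(2)\colon\fb_k\to\fb_k$, induced by the degree $2$ map of the sphere;
\item $w\colon\fb_{k+1}\to\fb_k$, the loops on the Lie map sending the generator to $[\iota,\iota]$; and
\item a Hopf invariant $H\colon\fb_k\to\fb_{k+1}$, which is any map of degree $1$ in weight $2^{k+1}$.
\end{enumerate}
The next lemma is James's theorem \cite{J}, with the same cohomological proof.

\begin{lem}\label{EHP}
The map $H$ has unit degree in every weight divisible by $2^{k+1}$, and
\[ \LL(S^{2^kd})\longrightarrow\fb_k\xrightarrow{\ H\ }\fb_{k+1} \]
is a fibre sequence of Lie algebras.
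\end{lem}

\begin{proof}
Let $t=2^kd$. The $\Z_{(2)}$-cohomology of $C_+\fb_k=\TT(S^t)$ has a basis $\xi_i$ dual to the powers of the generator. Let $\xi'_i$ be the corresponding basis for $\fb_{k+1}$. Then $(\xi'_1)^i=i!\,\xi'_i$, while $\xi_2^i$ is $2^{-i}(2i)!\,\xi_{2i}$ for even $t$ and $i!\,\xi_{2i}$ for odd $t$. So $H^*\xi'_i$ is a unit multiple of $\xi_{2i}$. It follows that, mod $2$, the cohomology of $C_+\fb_k$ is free over that of $C_+\fb_{k+1}$ on $1$ and $\xi_1$.

The fibre $\fk$ of $H$ is the totalization of the cosimplicial Lie algebra $\fb_k\times\fb_{k+1}^{\times\bullet}$. The normalization of its $i^{\mathrm{th}}$ smash power vanishes above cosimplicial degree $i$. So the totalization of that power is a finite limit and commutes with homotopy orbits. By Theorem~\ref{CE thm}(a) and (b), $C_+\fk$ is therefore, in each weight, the totalization of the cobar construction $C_+\fb_k\wedge(C_+\fb_{k+1})^{\wedge\bullet}$. The resulting Eilenberg--Moore spectral sequence is finite in each weight, and it collapses by the freeness above. Thus $H_*C\fk$ is one-dimensional. Since $\fb_{k+1}$ vanishes in weight $2^k$, the unit $\LL(S^t)\to\fb_k$ lifts to $\fk$, and the lift is an isomorphism on $H_*C$.
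\end{proof}

\begin{lem}\label{relations}
The following relations hold between underlying maps of spectra.
\begin{enumerate}
\item If $t$ is even and positive, then $2\,\LL(2)=4$ on $\LL(S^{t+1})$.
\item $2Hg=8H$ on $\fb_k$ for all $k$.
\item If $2^kd$ is even, then $H\colon\fb_k\to\fb_{k+1}$ and $w\colon\fb_{k+1}\to\fb_k$ satisfy $4H=0$ and $2w=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{thin lemma}(b), two maps of the same degree agree after multiplication by $2$. Apply this to the pairs $(\Omega\LL(2),2)$, $(Hg,4H)$ and $(w,0)$. If $2^kd$ is even, then (a) and (b) give $4H=2Hg=8H$.
\end{proof}

Let $M=P^{n-1}(2)$, with homology generators $u$ and $v$ in degrees $d-1$ and $d$. Let $\fg=\LL(\Sigma M)=\LL(P^n(2))$. The pinch map $q$ gives a fibre sequence of Lie algebras
\begin{equation}\label{pinch}
\fb_0\xrightarrow{\ \delta\ }\ff\longrightarrow\fg\xrightarrow{\ \LL(q)\ }\LL(S^n).
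\end{equation}
Give $M$ the decreasing filtration with $F^0M=M$, $F^1M=S^{d-1}$ and $F^2M=0$. This filters $\fg$ and $\ff$ by the number of letters $u$. By Lemma~\ref{elimination}, $\gr\ff$ is free on the spheres $S^{(j+1)d}$, $j\ge 0$, corresponding to the brackets $x_j$. They have weight $j+1$ and filtration $1$. In particular $\ff$ is thin.

The same holds with $M$ replaced by the contractible complex $M'=S^{d-1}\cup_1e^d$, and in that case $\delta$ is an equivalence. The map $M'\to M$ of degree $1$ on the top cell and degree $2$ on the bottom cell multiplies each $x_j$ by $2$. So we may orient the spheres $(C\ff)_m$ in such a way that $\delta$ has degree $2$ in every weight.

\begin{lem}\label{tower}
There are Lie maps $y_k\colon\ff\to\fb_k$ of unit degree in weight $2^k$, and integers $\epsilon_k\in\{0,1\}$, such that $y_0\delta=g$ and
\[ Hy_k=2y_{k+1}+\epsilon_kwy_{k+2}\qquad\text{for all }k\ge 0. \]
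\end{lem}

\begin{proof}
A null homotopy of $2\circ q$ gives a map from \eqref{pinch} to the path fibration of $\LL(S^n)$, and hence a map $y_0$ with $y_0\delta=g$. It has degree $1$ in weight $1$.

Let $h_k\colon\fb_0\to\fb_k$ be the $k$-fold composite of Hopf invariants. Its degree $e_k$ in weight $2^k$ is a unit by Lemma~\ref{EHP}. Suppose inductively that $y_k\delta$ and $gh_k$ have the same degree in every weight. Then $Hy_k\delta$ has degree $4e_{k+1}$ in weight $2^{k+1}$, so $Hy_k$ has degree $2e_{k+1}$ there. Choose $y_{k+1}$ of degree $e_{k+1}$ in that weight. Then $y_{k+1}\delta$ and $gh_{k+1}$ have the same degree in weight $2^{k+1}$. They have the same degree in every weight, because the rational cohomology ring of $C_+\fb_{k+1}$ is generated by its class of weight $2^{k+1}$. This continues the induction.

The element $Hy_k-2y_{k+1}$ lies in the kernel described in Lemma~\ref{thin lemma}(b), and $wy_{k+2}$ is the nonzero element of that kernel.
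\end{proof}

Using loop multiplication, define a Lie map
\[ \Theta\colon\prod_{k\ge 0}\fb_k\longrightarrow\prod_{k\ge 0}\fb_{k+1},\qquad (b_k)\longmapsto(Hb_k-2b_{k+1}-\epsilon_kwb_{k+2}). \]
The products are finite in each weight. Let $\fa$ be the fibre of $\Theta$. By Lemma~\ref{tower}, the map $(y_k)$ lifts to a Lie map $y\colon\ff\to\fa$.

\begin{lem}\label{homology of a}
The map $H_*U\ff\to H_*U\fg=\F\langle u,v\rangle$ is injective with image $UL^0$. The lift $y$ can be chosen so that $H_*Uy$ is the projection $UL^0\to U(L^0/L^1)$.
\end{lem}

\begin{proof}
Filter the $k^{\mathrm{th}}$ factor of both the source and the target of $\Theta$ by placing weight $m$ in filtration $m/2^k$. The term $Hb_k$ preserves this filtration, and the other two terms strictly raise it. So $\Theta$ is filtered and $\gr\Theta=\prod H$. By Lemma~\ref{EHP},
\[ \gr\fa\simeq\prod_{k\ge 0}\LL(S^{2^kd}), \]
with all generators in filtration $1$.

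Since $C\ff$ is concentrated in filtration $1$, the generators given by Lemma~\ref{thin lemma}(a) exhibit $\Sigma\ff$ as the free filtered Lie algebra on spheres of filtration $1$. The spaces of filtered and unfiltered maps from $\ff$ to each of the factors above therefore agree. So we may take $y$ to be filtered. Then $\gr y$ sends $\tau_k$ to a unit multiple of the $k^{\mathrm{th}}$ generator, and it kills the other $x_j$ for reasons of weight and filtration. Hence on the homology of associated graded objects, the maps $U\fg\leftarrow U\ff\to U\fa$ induce the inclusion and projection
\[ \F\langle u,v\rangle\longleftarrow UL^0\longrightarrow U(L^0/L^1). \]

In all three enveloping algebras, the graded piece of weight $m$ and filtration $i$ is a wedge of spheres of dimension $md-i$. So the filtrations are skeletal filtrations, and the display shows the mod $2$ cellular chain complexes. The differential is zero on the left because $M$ is a mod $2$ Moore spectrum. It is then zero in the middle by injectivity, and on the right by surjectivity.
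\end{proof}

Fix such a $y$, and define $T^n$ to be the cofibre of the map of spectra $y\delta\colon\fb_0\to\fa$. It is graded by weight.

\begin{proof}[Proof of Theorem~\ref{splitting thm}(a)]
We use two elementary facts. First, if a self-map $\varphi$ satisfies $\varphi\psi=\psi\varphi=c$ for some map $\psi$ and integer $c$, then $c^2$ annihilates the fibre and cofibre of $\varphi$. Second, if $c$ and $c'$ annihilate two terms of a cofibre sequence, then $cc'$ annihilates the third.

Let $\Theta'$ be the restriction of $\Theta$ to $\prod_{k\ge 1}\fb_k$, regarded as a self-map of that spectrum. By Lemma~\ref{relations}(c) we have $4\Theta'=-8$, so $2^6$ annihilates the fibre of $\Theta'$. This is also the fibre of the projection $\fa\to\fb_0$. The composite of $y\delta$ with that projection is $g$, so there is a cofibre sequence
\[ \operatorname{fib}(\Theta')\longrightarrow T^n\longrightarrow\operatorname{cofib}(g\colon\fb_0\to\fb_0). \]
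It remains to show that $2^{10}$ annihilates the last term. If $n$ is odd, then $2g=4$. If $n$ is even, then $H\circ 2(g-4)=0$ by Lemma~\ref{relations}(b), so $2(g-4)$ factors through $\LL(S^d)\to\fb_0$. Since $d$ is odd, $2(g-2)$ vanishes on $\LL(S^d)$ by Lemma~\ref{relations}(a). Therefore $4(g-2)(g-4)=0$, that is, $g(24-4g)=32$.
\end{proof}

\section{Splittings of $E\wedge\LL(P^n(2))$}

In this section we prove Theorems~\ref{splitting thm}(b) and~\ref{height thm}. Let $E$ be as in Theorem~\ref{splitting thm}, and let
\[ R=\tau_{\ge 0}E\times_{H\pi_0E}H\Z_{(2)}. \]
Then $E$ is an $R$-algebra, $R$ is as in Section~\ref{lie section}, and $\eta\in 2\pi_1R$. It suffices to split $R\wedge\LL(P^n(2))$. We extend scalars to $R$ in all the constructions of Section~\ref{hopf section} without changing notation.

A \emph{Moore module} is an $R$-module which in each weight is a finite wedge of modules $R\wedge P^j(2)$. The next lemma is the only place where the hypothesis on $\eta$ is used.

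\begin{lem}\label{moore modules}\leavevmode
\begin{enumerate}
\item A smash product of Moore modules is a Moore module.
\item Every homogeneous homology class of a Moore module is the image of the top class under a map from some $R\wedge P^j(2)$.
\item A map of Moore modules which is injective on homology has a left inverse.
\end{enumerate}
\end{lem}

\begin{proof}
Twice the identity of the Moore spectrum is $i\eta q$, where $i$ is the inclusion of the bottom cell. This vanishes over $R$, since $\eta$ is divisible by $2$ and $2i=0$. Part (a) follows. For (b), take sums of identity maps and of the maps $iq\colon P^j(2)\to P^{j+1}(2)$.

For (c), note that the homology of a Moore module is free over the exterior algebra on the Bockstein $\beta$. If $A\to B$ is injective on homology, then it is injective on $H_*/\beta H_*\cong\beta H_*$. Choose wedge summands of $B$ whose top classes form a basis for the cokernel on $H_*/\beta H_*$, and let $B'$ be their wedge. Then $A\vee B'\to B$ is a homology isomorphism.
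\end{proof}

\begin{prop}\label{one step}
There is a Moore module $W$, concentrated in weights at least $3$, and an equivalence of graded $R$-modules
\[ R\wedge\LL(P^n(2))\simeq(R\wedge T^n)\vee\LL(\Sigma W). \]
\end{prop}

\begin{proof}
Each generator $z_\alpha$ of Proposition~\ref{CMN algebra} is a sum of left-normed commutators. By Lemma~\ref{moore modules}(a) and (b), there is therefore a composite
\[ W_\alpha\longrightarrow M^{\wedge m}\xrightarrow{\ \theta\ }\Omega\fg, \]
where $W_\alpha$ is a single Moore module placed in the weight $m$ of $z_\alpha$, which sends the top class to $z_\alpha\in H_*U\fg$. It sends the bottom class to $\beta z_\alpha$. Let $W=\bigvee W_\alpha$, and let $f\colon\LL(\Sigma W)\to\fg$ be the resulting Lie map. Then $H_*Uf$ is the inclusion of $UL^1$ in $\F\langle u,v\rangle$. By Lemmas~\ref{moore modules} and~\ref{retraction}, $\Omega f$ has a left inverse $\rho\colon\Omega\fg\to\Omega\LL(\Sigma W)$.

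Since $z_\alpha$ involves $u$, the module $\Sigma W_\alpha$ has dimension at most $md$, while $\LL_m(S^n)$ is $md$-connected. So $f$ lifts to $\ff$. Consider the Lie map
\[ (\rho,\Omega y)\colon\Omega\ff\longrightarrow\Omega\LL(\Sigma W)\times\Omega\fa. \]
By Lemma~\ref{homology of a}, it induces on $H_*C_+$ a map of coalgebras
\[ UL^0\longrightarrow UL^1\otimes U(L^0/L^1) \]
whose first component is the identity on $UL^1$ and whose second component is the projection. A primitive element killed by the projection lies in its Hopf kernel $UL^1$. So the coalgebra map is injective on primitives, and hence injective. Its source and target have the same dimension in each weight by the Poincar\'e--Birkhoff--Witt theorem. Thus $(\rho,\Omega y)$ is an equivalence.

As a module, $\fg$ is the cofibre of $\delta\colon\fb_0\to\ff\simeq\LL(\Sigma W)\vee\fa$. The first component of $\delta$ is null because $\rho$ is defined on $\Omega\fg$, and the second is $y\delta$. The proposition follows.
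\end{proof}

\begin{proof}[Proof of Theorem~\ref{splitting thm}(b)]
Apply Lemma~\ref{elimination} repeatedly to $\LL(\Sigma W)$, each time taking $A$ to be a single Moore summand of lowest weight. By Lemma~\ref{moore modules}(a), this writes $\LL(\Sigma W)$ as a wedge of modules $R\wedge\LL(P^j(2))$ with $j\ge n$. Their generators have weight at least $3$, and there are finitely many of each weight. Now apply Proposition~\ref{one step} to each of them, and iterate. In any given weight the process stops after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height thm}]
Part (a) follows from Theorem~\ref{splitting thm}, since $\pi_1MU=0$. By the Hopkins--Ravenel theorem \cite[Chapter~8]{R}, we have $L_hX\simeq L_hS^0\wedge X$, and $L_hS^0$ is obtained from spectra of the form $MU\wedge Y$ by finitely many cofibre sequences and retracts. Smashing these with $\LL(P^n(2))$ and using (a) proves (b).
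\end{proof}

\section{$v_1$-periodic homotopy}

In this section all spectra and smash products are $K(1)$-localized, and $K_*Z=\pi_*(KU\wedge Z)$ is graded mod $2$. Heuts proved that if $V$ is a finite type $1$ space with a $v_1$ self-map, then $\Phi\Sigma^2V\simeq\LL(\Sigma^2V)$ \cite[Section~2]{H}. The Adams map exists on $P^j(2)$ for $j\ge 5$ \cite[Proposition~2.11]{DM}. Therefore
\begin{equation}\label{heuts}
\Phi P^n(2)\simeq\LL(P^n(2))\qquad\text{for }n\ge 7.
\end{equation}

\subsection{The upper bound}

We begin with the $K$-theory of the weight $m$ part $T^n_m$ of $T^n$.

\begin{lem}\label{K-theory}
The group $K_*T^n_m$ has order $2$ if $m=1$, has order $4$ if $m=2^k$ with $k\ge 1$, and is zero otherwise.
\end{lem}

\begin{proof}
Let $t$ be even. By \cite{AM}, $\LL_i(S^{t+1})$ is $K(1)$-acyclic for $i>2$. The layer $\LL_2(S^{t+1})=\Sigma^t\RP_{t+1}^\infty$ has $K$-theory $\Z_2$, in even degree. So when $2^kd$ is even, $K_*\fb_k$ consists of one copy of $\Z_2$ in weight $2^k$ and one in weight $2^{k+1}$. As these groups are torsion-free, Lemma~\ref{relations} shows that $g_*=2$ and $H_*=0$ on them, and that the maps $w$ occurring in $\Theta$ induce zero.

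Fix a weight $m$. Let $A$ and $B$ be the weight $m$ parts of $K_*\fb_0$ and $\bigoplus_{k\ge 1}K_*\fb_k$. If $n$ is odd, we have just described $A$. If $n$ is even, then for reasons of weight and parity Lemma~\ref{EHP} gives a short exact sequence
\[ 0\longrightarrow K_*\LL(S^d)\longrightarrow K_*\fb_0\xrightarrow{\ H_*\ }K_*\fb_1\longrightarrow 0. \]
By Lemma~\ref{relations}, $g_*$ acts by $2$ on the subgroup and by $4$ on the quotient. In both cases $g_*$ is injective on $A$ with finite cokernel.

The map $\Theta_*\colon A\oplus B\to B$ is $(a,b)\mapsto H_*a-2b$. Let $c$ be the order of the image of $H_*\colon A\to B/2B$. Then $\coker\Theta_*$ has order $|B/2B|/c$, and $\ker\Theta_*$ projects isomorphically onto a subgroup of index $c$ in $A$. Now $K_*\fa_m$ is an extension of $\ker\Theta_*$ by $\coker\Theta_*$, and the composite $A\to K_*\fa_m\to A$ is $g_*$. Hence
\[ |K_*T^n_m|=\frac{|B/2B|\cdot|\coker g_*|}{c^2}. \]
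If $m$ is not a power of $2$, then $A=B=0$. The other cases are as follows.
\[
\begin{array}{ll|ccc}
 & & |B/2B| & |\coker g_*| & c\\ \hline
m=1 & & 1 & 2 & 1\\
m=2 & n\text{ odd} & 2 & 2 & 1\\
m=2 & n\text{ even} & 2 & 8 & 2\\
m=4 & n\text{ odd} & 4 & 1 & 1\\
m=4 & n\text{ even} & 4 & 4 & 2\\
m=2^k\ge 8 & & 4 & 1 & 1
\end{array}
\]
The stated orders can be read off from the table.
\end{proof}

The Adams operation $\psi^5$ is an $E_\infty$-automorphism of $2$-complete $KU$. Let $J$ be the $E_\infty$-ring of homotopy fixed points of the resulting action of $\Z$, that is, the fibre of $\psi^5-1$. Then $\pi_1J=\Z/4$. Since $2\eta=0$, we have $\eta\in 2\pi_1J$, so Theorem~\ref{splitting thm} applies with $E=J$.

\begin{lem}\label{small}
If $K_*Z$ has order at most $4$, then $4$ annihilates $J\wedge Z$.
\end{lem}

\begin{proof}
The spectrum $J\wedge Z$ is the fibre of $\psi^5-1$ on $KU\wedge Z$. If $2K_*Z=0$, then $KU\wedge Z$ is a wedge of suspensions of $KU/2$ and is annihilated by $2$. So the fibre is annihilated by $4$.

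Otherwise, after a suspension, $KU\wedge Z\simeq KU/4$ as a $KU$-module. Since $\pi_1(KU/4)=0$, a $\psi^5$-semilinear self-map of $KU/4$ is determined up to homotopy by its effect on $\pi_0$. So the operation on $KU\wedge Z$ corresponds to $(a\psi^5)\wedge 1$ on $KU\wedge S^0/4$, for some odd integer $a$. Thus $J\wedge Z\simeq\operatorname{fib}(a\psi^5-1)\wedge S^0/4$, and $4$ annihilates the Moore spectrum $S^0/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm}(a)]
Let $X=\LL(P^n(2))$. By Theorem~\ref{splitting thm}(b) and Lemmas~\ref{K-theory} and~\ref{small}, $4$ annihilates $J\wedge X$.

The group $K_0KU$ consists of the continuous functions $\Z_2^\times\to\Z_2$, and $5$ topologically generates a subgroup of index $2$ in $\Z_2^\times$ which is isomorphic to $\Z_2$. Hence $K_0J\cong\Z_2^2$ and $K_1J=0$. In particular $J$ is dualizable in the $K(1)$-local category \cite{HS}. Its Euler characteristic is a composite
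\[ \chi\colon S^0\longrightarrow J\wedge DJ\longrightarrow S^0 \]
whose image in $\pi_0KU$ is $2$. The $K(1)$-local sphere has $\pi_0=\Z_2\oplus\Z/2$ \cite{Bo}, so $4\chi=8$. Multiplication by $\chi$ on $X$ factors through $J\wedge DJ\wedge X$, which is annihilated by $4$. Therefore $8$ annihilates $X$, and we conclude by \eqref{heuts}.
\end{proof}

\subsection{Families of order 8}

We first pass to a convenient dimension. Retracts of this kind were used for loop spaces by Chen and Wu \cite{ChW}.

\begin{lem}\label{retracts}
For every $j\ge 0$, the spectrum $\LL(P^{n+j(2n-3)}(2))$, with its generators in weight $2j+1$, is a graded retract of $\LL(P^n(2))$.
\end{lem}

\begin{proof}
We argue over the $2$-local sphere. Let $M=P^{n-1}(2)$. Its self-duality gives maps $\omega\colon S^{2n-3}\to M\wedge M$ and $\epsilon\colon M\wedge M\to S^{2n-3}$. In homology, $\omega=uv+vu$ and $\epsilon(uv)=\epsilon(vu)=1$. Let $W=\Sigma^{j(2n-3)}M$, and consider
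\[ \sum_i\binom{j}{i}\,\omega^{\wedge i}\wedge 1\wedge\omega^{\wedge(j-i)}\colon W\longrightarrow M^{\wedge(2j+1)}. \]
In homology this sends $x\in H_*M$ to the Lie element $\ad^j([u,v])(x)$. Its weight is odd, so the left-normed commutator fixes it mod $2$ by the Dynkin--Specht--Wever formula. The map $1\wedge\epsilon^{\wedge j}$ sends $\omega^jx$ to $x$, and it kills the terms ending in $\omega$ because $\epsilon(\omega)=0$. So composing with $\theta$ gives a Lie map $\LL(\Sigma W)\to\LL(\Sigma M)$ for which $W\to\TT(M)$ is split injective. Taking smash powers, $\TT(W)\to\TT(M)$ is split injective, and Lemma~\ref{retraction} applies.
\end{proof}

\begin{lem}\label{order eight}
If $n\equiv 3\pmod 4$, then $\pi_{8i+6}\LL_2(P^n(2))$ contains an element of order $8$ for every $i$.
\end{lem}

\begin{proof}
Let $X=\Sigma\LL_2(P^n(2))$, the quadratic extended power of $S^d\cup_2e^{d+1}$, where $d=n-1\equiv 2\pmod 4$. Let $A=\Sigma^d\RP_d^\infty$ be the extended power of $S^d$. Let $\iota\colon S^{2d}\to A$ be its bottom cell, with cofibre $B=\Sigma^d\RP_{d+1}^\infty$ and connecting map $\gamma\colon B\to S^{2d+1}$.

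The spectrum $X$ is filtered with quotients $A$, $S^{2d+1}$ and $\Sigma B$, and the middle cell is attached by $2\iota$. Comparison with the contractible complex $S^d\cup_1e^{d+1}$ shows that $X/A$ is the cofibre of $2\gamma$. As $d$ is even, the transfer $A\to S^{2d}$ has degree $2$ on the bottom cell, so $2\gamma=0$. Thus $X$ is the cofibre of a map
\[ (2\iota,\kappa)\colon S^{2d}\vee B\longrightarrow A. \]

The Kahn--Priddy map $\RP^\infty\to S^0$ is a $K(1)$-equivalence which restricts to $\eta$ on the bottom cell. So $\RP_2^\infty$ is equivalent to the cofibre of $\eta$. The Thom isomorphism for spin bundles and Wood's cofibre sequence $\Sigma KO\to KO\to KU$ now give $KO\wedge A\simeq KU$. A generator of $\pi_{2l}KU$ defines a $KO$-module map $c_l\colon\Sigma^{2l}KO\to KU$ with cofibre $\Sigma^{2l+2}KO$. Since $K_*B$ is torsion-free of rank one, $\iota$ is a unit multiple of $c_d$. Hence $KO\wedge B\simeq\Sigma^{2d+2}KO$, and $\kappa=ac_{d+1}$ for some $a\in\Z_2$.

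In $\pi_0(KU\wedge_{KO}KU)\cong\Z_2^2$, the maps $c_d$ and $c_{d+1}$ give the vectors $(1,1)$ and $(1,-1)$. So $K_0X$ has the same order as $\Z_2/4a$. By Proposition~\ref{one step} and Lemma~\ref{K-theory}, $K_*X$ has order $4$. Hence $a$ is a unit.

It follows that the cofibre $N$ of $\kappa$ satisfies $KO\wedge N\simeq\Sigma^{2d+4}KO$, and that $X$ is the cofibre of a map $S^{2d}\to N$ whose image in $K_0$ has index $4$. Let $t\equiv 0\pmod 8$, so that $t-2d\equiv 4\pmod 8$. Complexification is an isomorphism on $KO_tN\cong\Z_2$, and has image of index $2$ on $KO_tS^{2d}\cong\Z_2$. Since $KO_{t-1}S^{2d}=0$, we get
\[ KO_tX=KO_tN/KO_tS^{2d}\cong\Z/8. \]
The operation $\psi^3$ acts on $KO_tS^{2d}$, and hence on $KO_tN$, by $3^{(t-2d)/2}\equiv 1\pmod 8$. So it acts trivially on $KO_tX$. As $X$ is the fibre of $\psi^3-1$ on $KO\wedge X$ \cite{Bo}, the group $\Z/8$ embeds in $\pi_{t-1}X=\pi_{t-2}\LL_2(P^n(2))$.
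\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm}(b)]
Since $2n-3$ is odd, there are infinitely many $j\ge 0$ with $n+j(2n-3)\equiv 3\pmod 4$. For each of them, Lemmas~\ref{retracts} and~\ref{order eight} give an element of order $8$ in $\pi_{8i+6}\LL_{4j+2}(P^n(2))$. These elements lie in different weights. By \eqref{heuts}, they generate a free $\Z/8$-module of infinite rank in $v_1^{-1}\pi_{8i+6}(P^n(2))$. The latter group is a $\Z/8$-module by part (a), so this submodule is a direct summand.
\end{proof}

\end{document}
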